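\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}

\title[Infinite-time bubbling in every dimension]{Green's matrix and infinite-time bubbling for the critical heat equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of $u_t=\Delta u+u^{\frac{n+2}{n-2}}$ with zero boundary values in a smooth bounded domain $\Omega\subset\R^n$, $n\ge3$. For distinct points $q_1,\dots,q_k\in\Omega$, let $\rho(q)$ be the least eigenvalue of the associated matrix of Green and Robin functions. Cort\'azar, del Pino and Musso found solutions that bubble at these points in infinite time when $n\ge5$ and $\rho(q)>0$. We prove that such solutions exist for every $n\ge3$ if $\rho(q)>0$, and also if $\rho(q)=0$ and $\nabla\rho(q)\neq0$. None exists if $\rho(q)<0$. In a star-shaped domain, bubbling at $q$ is therefore possible exactly when the matrix is positive semidefinite. When $\rho(q)>0$ we find the rate of every positive solution that bubbles at $q$: the scales behave like $e^{-2\gamma(q)t}$ if $n=3$, like $e^{-(c(q)+o(1))\sqrt t}$ if $n=4$, and like $t^{-1/(n-4)}$ if $n\ge5$.
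\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Throughout, $\Omega\subset\R^n$ is a smooth bounded domain, $n\ge3$ and $p=\frac{n+2}{n-2}$. We are interested in positive classical solutions of
\begin{equation}\label{P}
u_t=\Delta u+u^p\ \text{ in }\Omega\times(0,\infty),\qquad u=0\ \text{ on }\pp\Omega\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
that become unbounded as $t\to\infty$. We ask at which points this can happen, and how fast.

Along a solution, the energy
$$E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$$
satisfies $\frac d{dt}E(u)=-\int u_t^2$. For positive functions its loss of compactness is due \cite{St} to the Aubin--Talenti bubbles
$$U_{\mu,\xi}(x)=\mu^{-\frac{n-2}2}U\Big(\frac{x-\xi}\mu\Big),\qquad U(y)=\alpha_n(1+|y|^2)^{-\frac{n-2}2},\quad\alpha_n=(n(n-2))^{\frac{n-2}4}.$$
These solve $\Delta U+U^p=0$ in $\R^n$ and all have the same energy $S_n$. Let $q=(q_1,\dots,q_k)$ consist of distinct points of $\Omega$. We say that a positive global solution \emph{bubbles at $q$} if there are $0<\mu_j(t)\to0$ and $\xi_j(t)\to q_j$ such that
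\begin{equation}\label{bub}
\Big\|u(\cdot,t)-\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}\Big\|_{H^1(\Omega)}\to0\quad\text{as }t\to\infty .
\end{equation}
As shown in \S\ref{s:apriori}, this implies that, uniformly in $\Omega$,
\begin{equation}\label{pointwise}
u(x,t)=\sum_jU_{\mu_j,\xi_j}(x)+o\Big(\sum_j(\mu_j+|x-\xi_j|)^{-\frac{n-2}2}\Big).
\end{equation}
Thus $u$ blows up exactly at the points $q_j$, with heights $(\alpha_n+o(1))\mu_j^{-(n-2)/2}$.

Unbounded solutions arise at the threshold between decay and finite-time blow-up \cite{NST,GV}. For radial threshold solutions in the unit ball, Galaktionov and King \cite{GK} found
\begin{equation}\label{GK}
\log\|u\|_\infty\sim\tfrac{\pi^2}4t\ \ (n=3),\qquad\log\|u\|_\infty\sim2\sqrt t\ \ (n=4),\qquad\mu\asymp t^{-\frac1{n-4}}\ \ (n\ge5).
\end{equation}

Without symmetry the problem is governed by Green's function. Let $\Gamma(x)=\alpha_n|x|^{2-n}$, so that $-\Delta\Gamma=c_n\delta_0$ with $c_n=\int_{\R^n}U^p$. Let $G(x,y)=\Gamma(x-y)-H(x,y)$ solve $-\Delta_xG=c_n\delta_y$ with zero boundary values. Define the symmetric matrix $\GG(q)$ by
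$$\GG(q)_{jj}=H(q_j,q_j),\qquad\GG(q)_{ij}=-G(q_i,q_j)\quad(i\ne j),$$
and let $\rho(q)$ be its least eigenvalue. By the Perron--Frobenius theorem $\rho(q)$ is simple, hence smooth in $q$, and has a unit eigenvector $\theta$ with positive entries.

Cort\'azar, del Pino and Musso \cite{CDM} proved that if $n\ge5$ and $\rho(q)>0$, then some solution bubbles at $q$, with $\mu_j\sim\beta_jt^{-1/(n-4)}$. For $n=3$, Ageno and del Pino \cite{AD} constructed a single bubble under the restriction $3\gamma(q)<\lambda_1$. Here $\lambda_1$ is the first Dirichlet eigenvalue and $\gamma(q)$ is defined below. They observe that this restriction fails near $\pp\Omega$ and obstructs the construction of several bubbles, and they state the nonradial case $n=4$ as an open problem. Our first result covers all dimensions and all $k$, includes semidefinite matrices, and has a converse. We write $PU_{\mu,\xi}$ for the function in $H_0^1(\Omega)$ with the same Laplacian as $U_{\mu,\xi}$.

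\begin{teo}\label{T1}
Let $n\ge3$ and $k\ge1$, and let $q_1,\dots,q_k$ be distinct points of $\Omega$.

\noindent{\rm(a)} Assume that
\begin{equation}\label{H}
\rho(q)>0,\qquad\text{or}\qquad\rho(q)=0\ \text{ and }\ \nabla\rho(q)\ne0 .
\end{equation}
Then for every small $\ve>0$ there are $a_j$ near $0$ and $z_j$ near $q_j$ such that the solution of \eqref{P} with
\begin{equation}\label{data}
u_0=\sum_{j=1}^k(1+a_j)PU_{\ve,z_j}
\end{equation}
is positive, global, and bubbles at $q$.

\noindent{\rm(b)} If a positive solution of \eqref{P} bubbles at $q$, then $\rho(q)\ge0$.
\end{teo}

\begin{corollary}\label{C1}
Let $n\ge3$ and let $\Omega$ be star-shaped. A positive solution bubbling at $q$ exists if and only if $\GG(q)$ is positive semidefinite.
\end{corollary}

To state the rates when $n=3$, let $G_\gamma=\Gamma-H_\gamma$ be the Dirichlet Green function of $-\Delta-\gamma$, $\gamma<\lambda_1$, normalized like $G$. Let $\GG_\gamma(q)$ be the corresponding matrix. We shall see that if $\rho(q)>0$, there is exactly one $\gamma=\gamma(q)\in(0,\lambda_1)$ for which the least eigenvalue of $\GG_\gamma(q)$ is zero.

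\begin{teo}\label{T2}
Assume $\rho(q)>0$ and let $u$ be any positive solution that bubbles at $q$. Then the parameters can be chosen so that $\|u-\sum_jPU_{\mu_j,\xi_j}\|_{H^1}=O(|\mu|^{\frac{n-2}2})$, and the following holds as $t\to\infty$.
\begin{itemize}
\item[(i)] If $n=3$, there is $\vartheta\in\ker\GG_{\gamma(q)}(q)$ with positive entries such that
$$\mu_j=\vartheta_j^2e^{-2\gamma(q)t}(1+o(1)),\qquad e^{\gamma(q)t}u\to\sum_j\vartheta_jG_{\gamma(q)}(\cdot,q_j)\ \text{ in }L^2(\Omega).$$
\item[(ii)] If $n=4$, then $\log(1/\mu_j)=\big(\sqrt2\,\rho(q)\,t\big)^{1/2}(1+o(1))$ and $\mu_i/\mu_j\to\theta_i/\theta_j$.
\item[(iii)] If $n\ge5$, then $\mu_j=\beta_jt^{-\frac1{n-4}}(1+o(1))$, where $\beta_j>0$ depends only on $\Omega$ and $q$.
\end{itemize}
\end{teo}

For $k=1$ we have $\rho>0$, so every point of every domain is a bubbling point, in every dimension. At the center of the unit ball, $\gamma=\pi^2/4$ for $n=3$ and $\rho=2\sqrt2$ for $n=4$, in agreement with \eqref{GK}. For $k\ge2$ the set $\{\rho=0\}$ is never empty: $\rho\to-\infty$ when two points collide, while $\rho>0$ for well separated points near $\pp\Omega$. Theorems \ref{T1}(b) and \ref{T2} assume no relation between the scales $\mu_j$. In particular, the rate found in \cite{CDM} is the only possible one when $\rho(q)>0$.

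We do not use the gluing method of \cite{CDM,AD}. In \S\ref{s:approx} and \S\ref{s:grad} we estimate a function close to $k$ bubbles in terms of $\|\Delta u+u^p\|_{L^2}$ and deduce a gradient inequality. It shows that a trajectory has small length while its energy exceeds $kS_n$. The equations for the scales are derived in \S\ref{s:param}. In \S\ref{s:apriori} we use positivity to control the remainder and to prevent a bubble from collapsing in finite time. Theorem \ref{T1} is proved in \S\ref{s:final} and Theorem \ref{T2} in \S\ref{s:rates}. The linear theory is postponed to \S\ref{s:linear}.

Several ingredients have a history. The energy expansion and the role of $\rho$ in elliptic problems go back to Bahri \cite{B}, Rey \cite{R} and Bahri, Li and Rey \cite{BLR}. Deducing finite length from a gradient inequality is the method of \L ojasiewicz and Simon \cite{Si}. Such inequalities near bubbles are due to Topping \cite{To}, to Malchiodi, Rupflin and Sharp \cite{MRS}, and, for the Yamabe functional in bounded domains, to Jin, Xiong and Zhou \cite{JXZ}. Proposition \ref{loj} is a non-sharp inequality of the same kind. Controlling modulation errors by the dissipation follows Collot, Merle and Rapha\"el \cite{CMR} and Kim and Merle \cite{KM}. The latter classify non-colliding sign-changing multi-bubbles in $\R^n$, $n\ge7$, under nondegeneracy assumptions, and find the rate $t^{-1/(n-3)}$ for certain singular interaction matrices. The operator we use for $n=3$ is a Laplacian with point interactions \cite{AGHH}. For infinite-time blow-up in $\R^3$ and $\R^4$ see \cite{DMW,WZZ}.

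Some questions are left open. We do not treat the case $\rho(q)=0=\nabla\rho(q)$, which cannot occur in star-shaped domains, nor the rate when $\rho(q)=0$. The particular solutions of \cite{CDM,AD} also come with finer pointwise expansions and a stability statement, which we do not claim for ours.

\section{The approximate solution and estimates of the error}\label{s:approx}

Fix $q$, and $d>0$ such that the balls $B(q_j,4d)$ are disjoint and lie in $\Omega$. Put $B_j=B(q_j,2d)$ and $G_j=G(\cdot,q_j)$. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$, $\|\phi\|=\|\nabla\phi\|_2$, $2^*=\frac{2n}{n-2}$ and $2_*=\frac{2n}{n+2}$. Set
$$U_j=U_{\mu_j,\xi_j},\qquad V=\sum_jPU_j,\qquad\La_j=\mu_j^{\frac{n-2}2},\qquad r_j=\mu_j+|x-\xi_j|,$$
$$\NN_\delta=\{u\in H^1_0(\Omega):\ \|u-V\|+|\mu|+|\xi-q|<\delta\ \text{ for some }\mu,\xi\}.$$
The number $\delta$ is always small. The constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, do not depend on it. By $o(1)$ we mean a quantity that tends to zero uniformly as $\delta\to0$. Along a bubbling solution it tends to zero as $t\to\infty$.

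Let $L=\Delta+pU^{p-1}$ and $Q(\psi)=\int_{\R^n}|\nabla\psi|^2-pU^{p-1}\psi^2$. We use the following classical facts \cite{R,BE,CDM}. The bounded solutions of $L\psi=0$ are the linear combinations of
$$Z_0=\alpha_n\frac{|y|^2-1}{(1+|y|^2)^{n/2}},\qquad Z_l=\pp_lU\quad(1\le l\le n).$$
The form $Q$ has Morse index one on $\dot H^1(\R^n)$, and these functions span its kernel.

Let $\zeta_j=\pp PU_j/\pp\La_j$ and $\zeta_j^0=\pp U_j/\pp\La_j=\mu_j^{2-n}Z_0(\frac{x-\xi_j}{\mu_j})$. Then $-\Delta\zeta_j=pU_j^{p-1}\zeta_j^0$ and $\int_{\R^n}pU_j^{p-1}\zeta^0_j=c_n$. Comparing boundary values of harmonic functions gives, in $C^1(\bar\Omega)$,
\begin{equation}\label{PU}
PU_j=U_j-\La_jH(\cdot,\xi_j)+O(\La_j\mu_j^2),\qquad\zeta_j=\zeta^0_j-H(\cdot,\xi_j)+O(\mu_j^2).
\end{equation}
The explicit formulas also give
\begin{equation}\label{basic}
U_j\asymp\La_jr_j^{2-n},\quad|\zeta_j|\lesssim r_j^{2-n},\quad|\pp_{\mu_j,\xi_j}\zeta_j|\lesssim r_j^{1-n},\quad\|U_j\|_2+\|U_j^{p-1}\|_{2_*}\lesssim\mu_j^{1/2}.
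\end{equation}
Outside $\bigcup_jB_j$ we have $V=O(|\La|)$, while in $B_j$
\begin{equation}\label{vj}
V=U_j+v_j,\qquad v_j=-(\GG(\xi)\La)_j+O\big(|\La|(|x-\xi_j|+|\mu|^2)\big).
\end{equation}
Since $\sum_jU_j\gtrsim|\La|$ in $\Omega$, the error $\RR=\Delta V+V^p=V^p-\sum_jU_j^p$ satisfies $|\RR|\lesssim|\La|\sum_jU_j^{p-1}$. Hence
\begin{equation}\label{err}
\|\RR\|_{2_*}\lesssim|\mu|^{1/2}|\La|,\qquad\|\RR\|_{n/2}\lesssim|\La|.
\end{equation}

\subsection*{The choice of the parameters}
Fix $W_0,\dots,W_n\in C_c^\infty(\R^n)$ with $\int W_lZ_i=\delta_{li}$ and $\int W_lU=0$. Since $Q(U)<0$, there is $0\le\eta\in C_c^\infty(\R^n)$ with $Q(\eta)<0$. Put $Y=L\eta$, and normalize $\eta$ so that $\int UY=(p-1)\int U^p\eta=1$. Write $\langle\psi,W\rangle_j=\int\psi(\xi_j+\mu_jy)W(y)\,dy$. For a bounded nonnegative $u\in\NN_\delta\cap H^2(\Omega)$ let
$$w=\Delta u+u^p,\qquad D=\|w\|_2,\qquad\EE=E(u)-kS_n .$$
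Along a solution, $w=u_t$ and $\dot\EE=-D^2$.

\begin{lemma}\label{mod}
There is a $C^1$ map $u\mapsto(\mu,\xi)$ on $\NN_\delta$ such that $\langle u-U_j,W_l\rangle_j=0$ for all $j,l$, and $\|u-V\|+|\mu|+|\xi-q|\lesssim\delta$. Let $b_j=\La_j\langle u-U_j,Y\rangle_j$. Along a solution in $\NN_\delta$,
\begin{equation}\label{speed}
|\dot\mu_j|+|\dot\xi_j|+\mu_j|\dot b_j|\lesssim D .
\end{equation}
\end{lemma}

\begin{proof}
The conditions with index $j$ involve only $(\mu_j,\xi_j)$, and read
$$\mu_j^{-\frac{n+2}2}\int u(x)\,W_l\Big(\frac{x-\xi_j}{\mu_j}\Big)dx=0 .$$
Let $(\mu',\xi')$ be as in the definition of $\NN_\delta$. After rescaling by $(\mu_j',\xi_j')$, the function $u$ is $O(\delta)$-close to $U$ in $L^{2^*}_{loc}$. At $U$ the conditions hold with parameters $(1,0)$, and their Jacobian is diagonal and invertible. The implicit function theorem gives a locally unique solution with $|\mu_j-\mu_j'|+|\xi_j-\xi_j'|\lesssim\delta\mu_j'$. Two choices of $(\mu',\xi')$ differ by $o(\mu_j')$, because their bubbles are close in $L^{2^*}$, so they give the same solution. Finally, differentiate in $t$ the conditions and the analogous formula for $b_j$. The terms containing $u_t$ are $O(D/\mu_j)$, and \eqref{speed} follows.
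\end{proof}

From now on we use these parameters, and write $u=V+\phi$ and $|b|=\max_j|b_j|$. For a bubbling solution they differ from the parameters in \eqref{bub} by $o(\mu_j)$. By \eqref{vj},
\begin{equation}\label{orth}
\langle\phi,W_l\rangle_j=O(|\La|),\qquad\La_j\langle\phi,Y\rangle_j=b_j+O(|\La|^2),\qquad|b|\lesssim\|\phi\|+|\La|^2 .
\end{equation}
The remainder solves
\begin{equation}\label{eqphi}
-\Delta\phi=A\phi+\RR-w,\qquad A=p\int_0^1(V+s\phi)^{p-1}ds,
\end{equation}
and $\|A-\sum_jpU_j^{p-1}\|_{n/2}+\|A-pV^{p-1}\|_{n/2}=o(1)$. The next proposition is proved in \S\ref{s:linear}.

\begin{prop}\label{lin}
Fix $r\in[2^*,\infty)$, let $1/\hat r=1/r+2/n$, and let $\delta$ be small.

\noindent{\rm(a)} Given $g\in L^{\hat r}(\Omega)$ and numbers $\tau_{jl}$, there are unique $\psi\in L^r(\Omega)$ and $c_{jl}\in\R$ with
$$\psi=(-\Delta)^{-1}\Big(A\psi+g+\sum_{j,l}c_{jl}W_l\big(\tfrac{\cdot-\xi_j}{\mu_j}\big)\Big),\qquad\langle\psi,W_l\rangle_j=\tau_{jl},$$
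where $(-\Delta)^{-1}$ is the Dirichlet inverse. Moreover $\|\psi\|_r+\|\Delta\psi\|_{\hat r}\lesssim\|g\|_{\hat r}+\sum\mu_j^{n/r}|\tau_{jl}|$.

\noindent{\rm(b)} The form $Q_V(\psi)=\int_\Omega|\nabla\psi|^2-pV^{p-1}\psi^2$ satisfies, on $H_0^1(\Omega)$,
$$Q_V(\psi)\ge c\|\psi\|^2-C\sum_j\La_j^2\Big(\langle\psi,Y\rangle_j^2+\sum_l\langle\psi,W_l\rangle_j^2\Big).$$
\end{prop}

\subsection*{The remainder and the energy}

\begin{lemma}\label{rem}
We have
\begin{equation}\label{H1}
\|\phi\|\lesssim D+|\mu|^{1/2}|\La| .
\end{equation}
If $n\le5$, then $\|\phi\|_s\lesssim|\La|+D$, where $s=13$ for $n=3$ and $s=10$ for $n=4,5$. If $n\ge6$, then $\phi=\phi'+\phi''$ with $\|\phi'\|_{2n}\lesssim|\La|$ and $\|r_j^{-2}\phi''\|_2\lesssim D$ for all $j$.
\end{lemma}

\begin{proof}
The function $\phi$ solves the problem of Proposition \ref{lin}(a) with $g=\RR-w$, $\tau_{jl}=O(|\La|)$ and $c_{jl}=0$. The choice $r=2^*$ and \eqref{err} give \eqref{H1}. For $n\le5$ take $r=s$, for which $\hat r\le\min(2,n/2)$.

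For $n\ge6$ let $\phi'$ be the solution with data $(\RR,\tau)$ and $r=2n$. Let $\phi''$ be the solution with data $(-w,0)$ and $r=\frac{2n}{n-4}$, so that $\hat r=2$. Uniqueness in $L^{2^*}$ gives $\phi=\phi'+\phi''$. Since $\|\phi''\|_{H^2}\lesssim D$, the last bound follows from Rellich's inequality, applied to an extension of $\phi''$ to $\R^n$.
\end{proof}

Put $\kappa=|\mu|^{1/2}+\|\phi\|^{p-1}=o(1)$. From $|u^p-V^p|\lesssim V^{p-1}|\phi|+|\phi|^p$, \eqref{basic}, \eqref{err} and \eqref{H1},
\begin{equation}\label{L1}
\Big\|u^p-\sum_jU_j^p\Big\|_1\lesssim\kappa(|\La|+\|\phi\|)\lesssim\kappa(|\La|+D).
\end{equation}

\begin{lemma}
We have
\begin{equation}\label{E1}
\EE=\frac{c_n}2\La\cdot\GG(\xi)\La-\frac12\int w\phi+o(\|\phi\|^2)+O(|\mu|^{1/2}|\La|^2),
\end{equation}
so that $|\EE|\lesssim|\La|^2+D^2$. Moreover
\begin{equation}\label{E2}
\frac{c_n}2\La\cdot\GG(\xi)\La+c\|\phi\|^2\le\EE+C|b|^2+C|\mu|^{1/2}|\La|^2 .
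\end{equation}
\end{lemma}

\begin{proof}
Let $I=\sum_j\int_{B_j}U_j^pv_j$. Up to errors $O(|\mu|^{1/2}|\La|^2)$, \eqref{basic} and \eqref{vj} give
$$\int|\nabla V|^2=k\int_{\R^n}U^{p+1}+I,\qquad\int V^{p+1}=k\int_{\R^n}U^{p+1}+(p+1)I,\qquad I=-c_n\La\cdot\GG(\xi)\La .$$
Thus $E(V)=kS_n+\frac{c_n}2\La\cdot\GG(\xi)\La+O(|\mu|^{1/2}|\La|^2)$. Next,
$$E(u)=E(V)-\int\RR\phi+\tfrac12Q_V(\phi)+o(\|\phi\|^2),\qquad\Big|\int\RR\phi\Big|\lesssim|\mu|^{1/2}(|\La|^2+\|\phi\|^2).$$
Proposition \ref{lin}(b) and \eqref{orth} give \eqref{E2}. Testing \eqref{eqphi} with $\phi$ gives $Q_V(\phi)=\int(\RR-w)\phi+o(\|\phi\|^2)$, and \eqref{E1} follows.
\end{proof}

\section{A gradient inequality}\label{s:grad}

Let $\omega_j=1$ if $n\le5$, $\omega_j=|\log\mu_j|$ if $n=6$, and $\omega_j=\mu_j^{(6-n)/2}$ if $n\ge7$. The next estimate is uniform in the ratios $\mu_i/\mu_j$.

\begin{lemma}\label{proj}
For each $j$,
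$$\int w\,\zeta_j=-c_n(\GG(\xi)\La)_j+O\big(\kappa(|\La|+D)+\omega_jD^2\big).$$
\end{lemma}

\begin{proof}
Since $w=\Delta\phi+u^p-\sum_iU_i^p$,
$$\int w\zeta_j=\int\Big(u^p-\sum_iU_i^p\Big)\zeta_j-\int pU_j^{p-1}\zeta_j^0\phi .$$
Outside $B_j$ we have $\zeta_j=O(1)$ and $U_j^{p-1}\zeta_j^0=O(\mu_j^2)$. By \eqref{L1}, that region contributes $O(\kappa(|\La|+D))$. In $B_j$ write $u=U_j+v$, with $v=v_j+\phi$, and $N=u^p-U_j^p-pU_j^{p-1}v$. The contribution of $B_j$ is
$$\int_{B_j}pU_j^{p-1}\zeta^0_jv_j+\int_{B_j}pU_j^{p-1}(\zeta_j-\zeta_j^0)v+\int_{B_j}N\zeta_j+O(|\La|^p).$$
By \eqref{vj}, the first term is $-c_n(\GG(\xi)\La)_j+O(|\mu||\La|)$. By \eqref{PU} and \eqref{basic}, the second is $O(\mu_j^{1/2}(|\La|+\|\phi\|))$. It remains to bound the third.

If $n\le5$, then $|N|\lesssim(U_j+|v|)^{p-2}v^2$, and the first factor is bounded in $L^{2n/(6-n)}$. Also $\zeta_j$ is bounded in $L^r$ for each $r<\frac n{n-2}$. Since $s>\frac{4n}{n-2}$, H\"older's inequality gives
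$$\int_{B_j}|N\zeta_j|\lesssim\|v\|_{L^s(B_j)}^2\lesssim|\La|^2+D^2.$$

If $n\ge6$, then $p\le2$ and $|N|\lesssim\min(|v|^p,U_j^{p-2}v^2)\lesssim|v_j+\phi'|^p+U_j^{p-2}|\phi''|^2$. Moreover $U_j^{p-2}|\zeta_j|\lesssim\mu_j^{(6-n)/2}r_j^{-4}$. Lemma \ref{rem} gives $\int_{B_j}|N\zeta_j|\lesssim|\La|^p+\omega_jD^2$.
\end{proof}

For the translations we use a Pohozaev identity. Let
$$g=\sum_i\La_iG(\cdot,\xi_i),\qquad\mathbf T=\nabla g\otimes\nabla g-\tfrac12|\nabla g|^2\,{\rm Id}.$$
The tensor $\mathbf T$ is divergence free away from the poles. Near $\xi_j$ we have $g=\La_j\Gamma(\cdot-\xi_j)+g_j$, with $g_j$ harmonic and $g_j(\xi_j)=-(\GG(\xi)\La)_j$. Letting the radius tend to zero, we find for small $r$
\begin{equation}\label{flux}
\int_{\pp B(\xi_j,r)}\mathbf T\mathbf n=-c_n\La_j\nabla g_j(\xi_j)=\frac{c_n}2\nabla_{\xi_j}\big(\La\cdot\GG(\xi)\La\big).
\end{equation}

\begin{prop}\label{loj}
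Assume \eqref{H} and let $\sigma=\frac1{2n-4}$. Then $|\La|^2\lesssim D$ and $|\EE|\lesssim D^{1+\sigma}$.
\end{prop}

\begin{proof}
We may assume $D\le1$. Multiply the identity of Lemma \ref{proj} by $\La_j$ and sum. Since $\|\La_j\zeta_j\|_2\lesssim\mu_j^{1/2}$ and $\La_j\omega_j\lesssim1$,
\begin{equation}\label{l1}
|\La\cdot\GG(\xi)\La|\lesssim\kappa(|\La|^2+D)+D^2 .
\end{equation}
Let $\chi\in C_c^\infty(B(q_j,3d))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_j$. Then
$$\int\chi\,w\,\nabla u=\int\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big)\nabla\chi-(\nabla u\cdot\nabla\chi)\nabla u .$$
The left side is $O(D)$. On the support of $\nabla\chi$ we have $V=g+o(|\La|)$ in $C^1$. By \eqref{H1}, the right side is $-\int\mathbf T\nabla\chi+O(D)+o(|\La|^2)$. So \eqref{flux} gives
\begin{equation}\label{l2}
|\nabla_\xi(\La\cdot\GG(\xi)\La)|\lesssim D+o(|\La|^2).
\end{equation}
At $\xi=q$ the left sides of \eqref{l1} and \eqref{l2} have no common zero with $|\La|=1$. Indeed, the first vanishes only if $\rho(q)=0$ and $\La=\pm\theta$, and then the second equals $|\nabla\rho(q)|$. By compactness their sum is at least $c|\La|^2$ for $\xi$ near $q$. Hence $|\La|^2\lesssim D$, and so $\kappa\lesssim D^\sigma$. Now \eqref{E1}, \eqref{H1} and \eqref{l1} give $|\EE|\lesssim D^{1+\sigma}$.
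\end{proof}

Suppose that $0<\EE\lesssim D^{1+\sigma}$ along a solution on $[t_1,t_2)$, for some $\sigma>0$. Then $-\frac d{dt}\EE^{\sigma/(1+\sigma)}\gtrsim D$, and therefore
\begin{equation}\label{length}
\int_{t_1}^{t_2}D\,dt\lesssim\EE(t_1)^{\frac\sigma{1+\sigma}} .
\end{equation}

\section{The equations for the scaling parameters}\label{s:param}

Here $u$ is a positive solution with values in $\NN_\delta$, and no assumption is made on $\rho(q)$. For $n\ge5$ let
$$\nu=\frac{2(n-4)}{n-2},\qquad c_*=\int_{\R^n}Z_0^2,\qquad h_j(s)=\frac{c_*s^{1-\nu}}{1-\nu}\ \ (n\ne6),\qquad h_j(s)=c_*\log s\ \ (n=6).$$
By \eqref{PU}, $\|\zeta_j\|_2^2=h_j'(\La_j)+O(1)$. For $n=4$ the same expansion gives $\|\zeta_j\|_2^2=16\pi^2|\log\La_j|+C_j+o(1)$, with a constant $C_j$ depending on $q_j$. In that case we define $h_j$, for small $s$, by $h_j(0)=0$ and $h_j'(s)=16\pi^2|\log s|+C_j$. Set
$$F_j=\int u\,G_j\quad(n=3),\qquad F_j=h_j(\La_j)+\int(u-PU_j)\zeta_j\quad(n\ge4).$$
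Since $\|\zeta_j\|_{2_*}\lesssim\omega_j$, for $n\ge4$ we have
\begin{equation}\label{Fh}
|F_j-h_j(\La_j)|\lesssim\omega_j(|\La|+\|\phi\|).
\end{equation}
In particular $-F_j\asymp\omega_j$ if $n\ge6$. We also put $f=(\kappa+|\xi-q|^{1/2})(|\La|+D)+D^2$.

\begin{lemma}\label{ode}
For every $n\ge3$,
\begin{equation}\label{F}
\dot F_j=-c_n(\GG(q)\La)_j+o(|\La|+D)+O(\omega_jD^2).
\end{equation}
For $n=3$ the error is $O(f)$.
\end{lemma}

\begin{proof}
For $n=3$ use Lemma \ref{proj} and $\|\zeta_j-G_j\|_2\lesssim(\mu_j+|\xi_j-q_j|)^{1/2}$. For $n\ge4$,
$$\dot F_j=\int w\zeta_j+\dot\La_j\big(h_j'(\La_j)-\|\zeta_j\|_2^2\big)-\dot\xi_j\cdot\int\zeta_j\,\pp_{\xi_j}PU_j+\int(u-PU_j)\pp_t\zeta_j .$$
By \eqref{speed}, $|\dot\La_j|\lesssim\mu_j^{(n-4)/2}D$, so the second term is $o(D)$. The third is $O(\La_jD)$, because $\zeta_j^0\pp_{\xi_j}U_j$ is odd about $\xi_j$ and $\pp_{\xi_j}(PU_j-U_j)=O(\La_j)$. By \eqref{basic}, the last is at most $CD(|\La|+\int|\phi|r_j^{1-n})$. Lemma \ref{rem} gives $\int|\phi|r_j^{1-n}\lesssim|\La|+\omega_jD$. Here we use that $s>n$ when $n\le5$, and that $\|r_j^{3-n}\|_2\lesssim\omega_j$ when $n\ge6$. Lemma \ref{proj} completes the proof.
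\end{proof}

For $\Psi\in H^2\cap H_0^1\cap C^{1/2}(\bar\Omega)$, \eqref{L1} gives
\begin{equation}\label{weak}
\int w\Psi=\int u\,\Delta\Psi+c_n\sum_i\La_i\Psi(q_i)+O(\|\Psi\|_{C^{1/2}}f).
\end{equation}
When $n=3$, let $\mathcal D$ be the space of functions
$$\Phi=\Psi+\sum_j\vartheta_jG_j,\qquad\Psi\in H^2\cap H^1_0,\quad\vartheta\in\R^k,\quad\Psi(q_i)=(\GG(q)\vartheta)_i\ \text{ for all }i.$$
The last condition says that $\Phi-\vartheta_i\Gamma(\cdot-q_i)$ vanishes at $q_i$. When we combine \eqref{weak} with Lemma \ref{ode}, the terms in $\La$ cancel:
\begin{equation}\label{pointint}
\int w\,\Phi=\int u\,\Delta\Psi+O\big((|\vartheta|+\|\Psi\|_{H^2})f\big)\qquad(n=3,\ \Phi\in\mathcal D).
\end{equation}
Note that $\Delta\Psi=\Delta\Phi$ away from the points $q_j$.

\section{A priori bounds for positive solutions}\label{s:apriori}

Let $\varphi_1>0$ be a first Dirichlet eigenfunction and $m=\int u\varphi_1$. Since $\int V\varphi_1\asymp|\La|$ and $\int_{B(\xi_j,\mu_j)}u^p\gtrsim\La_j$,
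\begin{equation}\label{m}
m\lesssim|\La|+\|\phi\|,\qquad|\La|\lesssim m+\|\phi\|,\qquad|\dot m|\lesssim D,\qquad\dot m\ge-\lambda_1m+c|\La| .
\end{equation}

\begin{lemma}\label{mass}
Let $u$ be a positive solution on $[t_0,T)$ with values in $\NN_\delta$ and with $\EE>0$.

\noindent{\rm(a)} There is a constant $K_0$ such that, for each $K\ge K_0$, the inequality $\sqrt\EE\le Km$ holds on $[t_0,T)$ if it holds at $t_0$.

\noindent{\rm(b)} Suppose that $\rho(q)\ge0$, that $\sqrt\EE+|b|\le Km$ at $t_0$ with $K\ge K_0$, and that $\delta$ is small depending on $K$. Then $|\La|+\|\phi\|+|b|\le C_Km$ on $[t_0,T)$.
\end{lemma}

\begin{proof}
(a) Since $u\ge0$, we have $|\phi|\le u+V$. The compactness of $H^1_0\subset L^2$ then gives, for each $\beta>0$,
$$\|\phi\|_2\le\beta\|\phi\|+C_\beta\int|\phi|\varphi_1\le\beta\|\phi\|+C_\beta(m+C|\La|).$$
Hence \eqref{E1} and \eqref{H1} yield $\EE\le D^2/(8\lambda_1)+C_1(m+|\La|)^2$. So either $D^2\ge4\lambda_1\EE$ or $\EE\le2C_1(m+|\La|)^2$. In both cases
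$$\frac d{dt}\sqrt\EE=-\frac{D^2}{2\sqrt\EE}\le-2\lambda_1\sqrt\EE+C(m+|\La|).$$
With \eqref{m} this gives $\frac d{dt}(\sqrt\EE-Km)\le-2\lambda_1(\sqrt\EE-Km)$ for all large $K$.

(b) Constants may now depend on $K$. By (a), \eqref{E2} and \eqref{m},
$$|\La|+\|\phi\|\lesssim m+|b|,$$
so it suffices to bound $b$. The function $\phi_j(y)=\La_ju(\xi_j+\mu_jy)-U(y)$ satisfies
$$\Delta\phi_j+(U+\phi_j)^p-U^p=\mu_j^{\frac{n+2}2}w(\xi_j+\mu_jy).$$
Testing with $\eta$ gives $|b_j|\le C\mu_jD+o(|\La|+\|\phi\|)$. Therefore, whenever $|b|>m$, an index $j$ with $|b_j|=|b|$ satisfies $m<|b|\lesssim\mu_jD$. By \eqref{speed} and \eqref{m}, at almost all such times
$$\Big|\frac d{dt}|b|^2\Big|\lesssim D^2,\qquad\Big|\frac d{dt}m^2\Big|\lesssim\delta D^2 .$$
Suppose $|b(t)|>m(t)$. Let $t'$ be the last earlier time at which $|b|\le m$, or $t'=t_0$ if there is none. Then $\int_{t'}^tD^2\le\EE(t')\le K^2m(t')^2$. For small $\delta$ we get $m(t')\le2m(t)$, and then $|b(t)|^2\lesssim|b(t')|^2+m(t')^2\lesssim m(t)^2$.
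\end{proof}

We need a parabolic form of the Brezis--Kato argument \cite{BK}.

\begin{lemma}\label{reg}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $\Omega'$ be a translate of $\Omega/\ell$, with $0<\ell\lesssim1$. Let $u\ge0$ be a classical solution of $u_t=\Delta u+u^p$ in $(\Omega'\cap B(0,1))\times(-1,0)$ that vanishes on $\pp\Omega'$. If $\sup_t\|(u-M)_+\|_{L^{2^*}}\le\delta_0$, then $u+|\nabla u|\le C(M,\Omega)$ in $(\Omega'\cap B(0,\frac12))\times(-\frac12,0)$.
\end{lemma}

\begin{proof}
Multiply the equation by $\chi^2u^{s-1}$, where $\chi$ is a space-time cut-off and $s\ge2$. The coefficient $u^{p-1}$ is a bounded function plus one with $L^{n/2}$ norm $O(\delta_0^{p-1})$. The latter is absorbed by Sobolev's inequality. A local space-time $L^s$ bound thus yields a local $L^{s(n+2)/n}$ bound. After a number of steps depending only on $n$, the function $u^p$ is bounded in $L^{n+3}_{loc}$. Linear parabolic estimates conclude the proof.
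\end{proof}

\begin{proof}[Proof of \eqref{pointwise}]
For a bubbling solution, $\EE$ decreases to $0$. Given $(x_0,t_0)$ with $t_0$ large, let $\ell=\frac12\min_jr_j(x_0,t_0)$. By \eqref{speed}, the parameters vary by $O(\ell\,\EE(t_0-\ell^2)^{1/2})=o(\ell)$ on $[t_0-\ell^2,t_0]$. After rescaling by $\ell$, the bubbles and their gradients are bounded in the unit cylinder, and $u-\sum U_j=o(1)$ in $L^{2^*}$. By Lemma \ref{reg} this difference is uniformly Lipschitz near the center, so it is $o(1)$ there.
\end{proof}

\subsection*{No collapse in finite time}
Consider the data \eqref{data}, with $|a|$, $|z-q|$ and $\ve$ small compared with $\delta$. Rescaled around $z_j$, the function $u_0$ equals $(1+a_j)U+O(\ve^{n-2})$ on compact sets. By the choice of $W_l$ and $Y$, at $t=0$
\begin{equation}\label{init}
|\mu_j-\ve|+|\xi_j-z_j|\lesssim\ve^{n-1},\qquad b=a+O(\ve^{n-2}),\qquad m\asymp\La_j\asymp\ve^{\frac{n-2}2}.
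\end{equation}
Also $E(u_0)=\sum_jE((1+a_j)U)+O(\ve^{n-2})\le kS_n-c|a|^2+C\ve^{n-2}$. Thus if $\EE(0)>0$, then
\begin{equation}\label{init2}
|a|+|b(0)|+\sqrt{\EE(0)}\le Km(0),
\end{equation}
with $K$ depending only on $\Omega$ and $q$.

In low dimensions a bubble of a sign-changing solution can collapse in finite time \cite{Sch}. For our data, positivity rules this out.

\begin{prop}\label{nocollapse}
Let $\rho(q)\ge0$ and let $\delta$ be small. Suppose that the solution with datum \eqref{data} lies in $\NN_\delta$ and has $\EE>0$ on $[0,T)$, with $T<\infty$. Then it is bounded on $[0,T)$, and hence continues past $T$.
\end{prop}

\begin{proof}
By Lemma \ref{reg} it suffices to bound each $\mu_j$ from below. If $n\ge6$, then \eqref{F} gives $|\dot F_j|\lesssim(1+D^2)|F_j|$. Since $\int_0^TD^2\le\EE(0)$, the quantity $\omega_j\asymp|F_j|$ stays bounded.

Let $n\le5$. Fix $t<T$ and put $\bar m=m(t)$ and $I=[\max(0,t-1),t]$. By \eqref{m}, $\bar m=o(1)$ and $\bar m\ge e^{-\lambda_1T}m(0)$. Lemma \ref{mass} applies, by \eqref{init2}. For $0\le t-s\le2$ we have
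$$m(s)\le e^{2\lambda_1}\bar m,\qquad\bar m\le m(s)+C\sqrt{\EE(s)}\lesssim m(s).$$
It follows that
\begin{equation}\label{onI}
|\La|+\|\phi\|\lesssim\bar m\ \text{ on }I,\qquad\int_ID^2\lesssim\bar m^2,\qquad u\gtrsim\bar m\ \text{ on }B_j\times I .
\end{equation}
For the last bound use $u(s)\ge e^{\Delta}u(s-1)\gtrsim m(s-1)$ on $B_j$ if $s\ge1$. If $s\le1$, use $u(s)\ge e^{s\Delta}u_0$ and $u_0\gtrsim m(0)\varphi_1$. Below, the constants $\tau$ and $\ell$ are fixed before $\delta$, and the terms $o(\bar m)$ may depend on them.

\medskip\noindent\emph{The case $n=3$.} Let $\mathcal H(r,s)=s^{-1/2}e^{-r^2/4s}$, let $\chi$ be the cut-off of Proposition \ref{loj}, and let $\ell^2\le\tau\ll1$. For $s_0=\max(0,t-\tau)\le s\le t$ put
$$\Phi(x,s)=\chi(x)\,\Gamma(x-q_j)\,\mathcal H(|x-q_j|,\,t-s+\ell^2).$$
Since $\mathcal H$ is even in $r$, we have $\Phi(\cdot,s)\in\mathcal D$. The function $\Phi_s+\Delta\Phi$ vanishes in $B_j\setminus\{q_j\}$ and is $O(e^{-c/\tau})$ elsewhere. By \eqref{pointint} and \eqref{onI},
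$$\int u(t)\Phi(t)\ge\int u(s_0)\Phi(s_0)-Ce^{-c/\tau}\bar m-o(\bar m).$$
If $s_0>0$, the first term on the right is at least $c\sqrt\tau\,\bar m$, by \eqref{onI}. If $s_0=0$, it is at least $c\bar m$, because $u_0\gtrsim\bar m/|x-q_j|$ for $\ell/2\le|x-q_j|\le d$. On the other hand,
$$\int u(t)\Phi(t)\le\int PU_j\,\Phi(t)+C(|\La|+\|\phi\|)\|\Phi(t)\|_{6/5}\le C_\ell\La_j(t)+C\ell^{1/2}\bar m .$$
Choosing $\tau$, then $\ell$, then $\delta$ small, we obtain $\La_j(t)\gtrsim\bar m$.

\medskip\noindent\emph{The case $n=4,5$.} We claim that $h_j(\La_j(t))\gtrsim\bar m$. We may assume $h_j(\La_j(t))\le\bar m$. Then \eqref{Fh}, \eqref{F} and \eqref{onI} give $h_j(\La_j)\lesssim\bar m$ on $I$. Since $h_j(s)/s\to\infty$ as $s\to0$, we get $\La_j=o(\bar m)$ on $I$. By \eqref{init}, $0\notin I$, so $I=[t-1,t]$.

Let $\Psi\in H_0^1$ solve $-\Delta\Psi=c_n\varrho$, where $\varrho\ge0$ is smooth, radial about $q_j$, supported in $B(q_j,\ell)$, and has integral one. Then $\Psi=G_j$ outside $B(q_j,\ell)$, and $\|G_j-\Psi\|_{2_*}\lesssim\ell^{1/2}$. Subtract \eqref{weak} from \eqref{F} and integrate over $I$. The terms $\La_i$ with $i\ne j$ cancel, so
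$$\Big[F_j-\int u\Psi\Big]_{t-1}^t=c_n\int_I\int u\varrho+o(\bar m)\ge c\bar m-o(\bar m),$$
with $c$ independent of $\ell$. Now $\zeta_j-G_j=o(1)$ in $L^{2_*}$, and also uniformly outside $B_j$. Hence on $I$
$$F_j-\int u\Psi=h_j(\La_j)+\int(u-PU_j)(\zeta_j-\Psi)-\int PU_j\Psi=h_j(\La_j)+O(\ell^{1/2}\bar m)+o(\bar m).$$
Since $h_j\ge0$, the claim follows by choosing $\ell$ and then $\delta$ small.
\end{proof}

\section{Final argument: proof of Theorem \ref{T1}}\label{s:final}

\subsection*{Proof of part (a)}
Assume \eqref{H} and fix $\delta$ so that the preceding results hold. Let $\mathcal B$ be the closed ball of radius $a_0\ll\delta$ about $(0,q)$ in $\R^k\times\R^{nk}$. For $(a,z)\in\mathcal B$ and small $\ve$, let $u$ be the solution with datum \eqref{data}. Let $[0,T)$ be the largest interval on which $u$ exists, lies in $\NN_\delta$ and has $\EE>0$. Put $T=0$ if $\EE(0)\le0$.

\medskip\noindent{\bf Step 1. The end of a trajectory.}
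Suppose $T>0$. By Proposition \ref{loj}, \eqref{length} and \eqref{init2}, $\int_0^TD\to0$ as $\ve\to0$, uniformly on $\mathcal B$. By \eqref{speed}, \eqref{m} and Lemma \ref{mass},
\begin{equation}\label{small}
|a|+\sup_{[0,T)}\big(|\mu|+|\xi-z|+m+\|\phi\|+|b|\big)\to0\quad\text{uniformly as }\ve\to0 .
\end{equation}
So $u$ stays in $\NN_{\delta/2}$. If $T<\infty$, then $u$ continues past $T$ by Proposition \ref{nocollapse}, and $\EE(T)=0$.

If $T=\infty$, then $\mu$, $\xi$ and $m$ converge, and $D\to0$ along a sequence of times. Along that sequence $\La$, $\|\phi\|$ and $m$ tend to zero, by Proposition \ref{loj}, \eqref{H1} and \eqref{m}. Hence $m(t)\to0$, and Lemma \ref{mass} shows that $\mu$, $\|\phi\|$ and $b$ tend to zero. Thus $u$ bubbles at $\xi(\infty)$.

In all cases $(b,\xi,\mu)(T)$ is defined, and $\mu(T)=0$ if and only if $T=\infty$.

\medskip\noindent{\bf Step 2. The end point depends continuously on $(a,z,\ve)$.}
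We use the continuous dependence of bounded solutions on their data \cite{QS}. At a parameter with $\EE(0)<0$ the assertion is clear. If $T<\infty$ and $\EE(T)=0$, then $D(T)\gtrsim|\La(T)|^2>0$. So $\EE$ crosses zero transversally, and $T$ is continuous at that parameter.

Suppose $T=\infty$ and let $\beta>0$ be small. Choose $t_1$ with $\EE(t_1)+m(t_1)<\beta$. Nearby parameters have $T>t_1$, satisfy the same inequality, and have nearby values of $(\mu,\xi)(t_1)$. By \eqref{length}, their functions $\mu,\xi,m$ vary by $O(\beta^{\sigma/(1+\sigma)})$ on $[t_1,T)$. Also $|b|\lesssim m$. Continuity follows.

\medskip\noindent{\bf Step 3. The choice of $a$ and $z$.}
Let $\mathcal F_\ve(a,z)=(b(T),\xi(T))$. By \eqref{init} and \eqref{small}, $\mathcal F_\ve\to{\rm Id}$ and $\mu(T)\to0$ uniformly on $\mathcal B$ as $\ve\to0$. Fix any small $\ve_0$, so that $|\mathcal F_\ve-{\rm Id}|\le a_0/2$ for $\ve\le\ve_0$. Let $q'$ satisfy $|q'-q|\le a_0/2$ and $\rho(q')>0$. The map ${\rm Id}-\mathcal F_\ve+(0,q')$ sends $\mathcal B$ into itself. At its fixed points, $b(T)=0$ and $\xi(T)=q'$.

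If $T<\infty$ at a fixed point, then $\EE(T)\le0$, and \eqref{E2} gives $|\mu(T)|\ge c\rho(q')^2$. So on the set of fixed points, the continuous function $|\mu(T)|$ takes no value in $(0,c\rho(q')^2)$. Choose $\ve_1<\ve_0$ so small that $|\mu(T)|<c\rho(q')^2$ on $\mathcal B$ when $\ve=\ve_1$.

We now use Browder's theorem \cite{Br}: for a continuous map $\mathcal B\times[\ve_1,\ve_0]\to\mathcal B$, the set of fixed points contains a connected set that meets both $\{\ve=\ve_1\}$ and $\{\ve=\ve_0\}$. On this set $\mu(T)$ vanishes where $\ve=\ve_1$, and hence everywhere. So for $\ve=\ve_0$ there is $(a,z)\in\mathcal B$ with $\mu(T)=0$ and $\xi(T)=q'$.

By \eqref{H}, $q$ is a limit of such points $q'$. By the compactness of $\mathcal B$ and Step 2, there is $(a,z)\in\mathcal B$ with $\mu(T)=0$ and $\xi(T)=q$ for $\ve=\ve_0$. By Step 1, this solution is global and bubbles at $q$. \qed

\subsection*{Proof of part (b)}
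Let $u$ be any positive solution that bubbles at $q$. From now on $t$ is large and constants may depend on $u$. The function $\EE$ decreases to $0$, and it is positive because $u$ is not eventually stationary. Lemma \ref{mass}(a) gives $\sqrt\EE\lesssim m$. Let
$$J=-\frac d{dt}\sqrt\EE\ge0,\qquad\text{so that}\qquad\int_t^\infty J\lesssim m(t).$$
Then $D^2=2J\sqrt\EE=o(J)$. Also $D^2\lesssim J(|\La|+D)$, so $D\lesssim|\La|+J$. Hence \eqref{F} becomes
\begin{equation}\label{FJ}
\dot F_j=-c_n(\GG(q)\La)_j+o(|\La|+\omega_jJ).
\end{equation}
We claim that, whatever the sign of $\rho(q)$,
\begin{equation}\label{Fm}
F_j\gtrsim m\qquad\text{if }n\le5 .
\end{equation}
For $n=3$ this holds because $G_j\gtrsim\varphi_1$. Let $n=4,5$, and write $\mathcal I(R)=\int_{|y|<R}UZ_0$ and $s_j=\mu_j^{(6-n)/2}$. Then $\int PU_j\zeta_j=s_j\mathcal I(d/\mu_j)+O(\La_j)$. For $n=4$ we have $\mathcal I(R)=16\pi^2\log R+O(1)$ and $h_j(\La_j)=s_j(16\pi^2|\log\mu_j|+O(1))$. For $n=5$, $\mathcal I(R)$ converges as $R\to\infty$ and $h_j(\La_j)=3c_*s_j$. In both cases we can fix $R\ge2$ so that
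$$h_j(\La_j)-\int PU_j\zeta_j+s_j\mathcal I(R)\ge cs_j .$$
On $B(\xi_j,R\mu_j)$ the integral of $u\zeta_j$ is $s_j(\mathcal I(R)+o(1))$, and that of $u\varphi_1$ is $o(s_j)$. Outside this ball $\zeta_j\gtrsim\varphi_1$, by \eqref{PU} and Hopf's lemma. Since $u>0$, \eqref{Fm} follows.

Suppose now that $\rho(q)<0$, and let $y=\sum_j\theta_jF_j$. Since $-\theta\cdot\GG(q)\La\gtrsim|\La|$, \eqref{FJ} gives
$$\dot y\ge-o(1)\,J\max_j\omega_j .$$
If $n\le5$, then $y\to0$. Integration over $(t,\infty)$ gives $y\le o(m)$, contrary to \eqref{Fm}. If $n\ge6$, then $-y\asymp\max_j\omega_j\to\infty$. But $\frac d{dt}\log(-y)\le J$, which is integrable, and we again have a contradiction. \qed

\subsection*{Proof of Corollary \ref{C1}}
Suppose $(x-x_0)\cdot\mathbf n\ge0$ on $\pp\Omega$. Take $\xi=q$ and $\La=\theta$ in the definitions of $g$ and $\mathbf T$. The field $\mathbf T(x-x_0)+\frac{n-2}2g\nabla g$ is divergence free away from the poles. Write $x-x_0=(x-q_j)+(q_j-x_0)$ and use \eqref{flux}. The flux of the field through a small sphere about $q_j$ is
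$$\tfrac{c_n}2\big[(n-2)\theta_j(\GG(q)\theta)_j+(q_j-x_0)\cdot\nabla_{q_j}\rho(q)\big].$$
The divergence theorem and Hopf's lemma give
$$c_n\Big[(n-2)\rho(q)+\sum_j(q_j-x_0)\cdot\nabla_{q_j}\rho(q)\Big]=\int_{\pp\Omega}(x-x_0)\cdot\mathbf n\,|\nabla g|^2>0 .$$
So $\rho(q)=0$ implies $\nabla\rho(q)\ne0$. Hence \eqref{H} is equivalent to $\rho(q)\ge0$. \qed

\section{The blow-up rates: proof of Theorem \ref{T2}}\label{s:rates}

Let $\rho=\rho(q)>0$ and $\GG=\GG(q)$, and let $u$ bubble at $q$. The differential inequality in the proof of Lemma \ref{mass}(a) gives $\sqrt\EE\le Km$ for large $t$, with a fixed $K$. In the proof of part (b) of that lemma, the smallness of $\delta$ depends only on this bound; the size of $|b(t_0)|/m(t_0)$ affects only the final constant. Starting from a large $t_0$, we obtain
\begin{equation}\label{all}
\sqrt\EE+|\La|+\|\phi\|\lesssim m .
\end{equation}
The bound on $\|\phi\|$ in the theorem follows once we show that $m\lesssim|\La|$.

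\subsection*{Dimension three}
For $v\in L^2(\Omega)$ let $\mathcal Kv$ be the unique element $\Psi+\sum_j\vartheta_jG_j$ of $\mathcal D$ with $-\Delta\Psi=v$. The operator $\mathcal K$ has kernel
$$c_3^{-1}\Big[G(x,y)+\sum_{i,j}(\GG^{-1})_{ij}G_i(x)G_j(y)\Big].$$
It is compact, self-adjoint and positive definite. Its kernel is positive, because a positive definite matrix with nonpositive off-diagonal entries has an inverse with nonnegative entries. So $L^2$ has an orthonormal basis of functions $\Phi_i=\gamma_i\mathcal K\Phi_i$, with $0<\gamma_1<\gamma_2\le\cdots$ and $\Phi_1>0$. Testing $\mathcal K$ with $\varphi_1$ shows that $\gamma_1<\lambda_1$.

The coefficients $\vartheta_j$ of $\Phi_1$ are positive, and $(-\Delta-\gamma_1)\Phi_1=c_3\sum_j\vartheta_j\delta_{q_j}$. Hence $\Phi_1=\sum_j\vartheta_jG_{\gamma_1}(\cdot,q_j)$, and the condition $\Phi_1\in\mathcal D$ reads $\GG_{\gamma_1}(q)\vartheta=0$. Since $\vartheta$ is positive, zero is the least eigenvalue of $\GG_{\gamma_1}(q)$. The matrix $-c_3\pp_\gamma\GG_\gamma(q)$ is the Gram matrix of the functions $G_\gamma(\cdot,q_j)$, so the least eigenvalue is strictly decreasing in $\gamma$. Thus $\gamma(q)$ is well defined and equals $\gamma_1$.

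Since $\|\zeta_j\|_2\lesssim1$, Lemma \ref{proj} gives $|\La|\lesssim D$. Hence $\EE\lesssim D^2$, and $\EE$ decays exponentially. By \eqref{length} with $\sigma=1$, we have $m+|\xi-q|\lesssim\sqrt\EE$. With \eqref{all} this gives $\int_t^{t+1}f\lesssim e^{-ct}m(t)$. Since $m\ge e^{-\lambda_1}m(t)$ on $[t,t+1]$, the function $f/m$ is integrable at infinity.

Let $y_i=\int u\Phi_i$. By \eqref{pointint}, for each fixed $i$,
$$\dot y_i=-\gamma_iy_i+O(f).$$
We have $m\lesssim y_1\le\|u\|_2\lesssim m$. So $\frac d{dt}\log y_1+\gamma_1$ is integrable, and $e^{\gamma_1t}y_1$ tends to some $a_*>0$. Then $e^{\gamma_1t}f$ is integrable, and $e^{\gamma_1t}y_i\to0$ for $i\ge2$. Therefore $e^{\gamma_1t}u\rightharpoonup a_*\Phi_1$ in $L^2$.

By \eqref{all}, every sequence $t\to\infty$ has a subsequence along which $e^{\gamma_1t}\La\to\La^*$ and $e^{\gamma_1t}\phi$ converges weakly in $H_0^1$. Also $PU_j/\La_j\to G_j$ in $L^2$. So $e^{\gamma_1t}u$ converges strongly in $L^2$, and $\sum_j(\La_j^*-a_*\vartheta_j)G_j\in H^1$. This forces $\La^*=a_*\vartheta$. After renaming $a_*\vartheta$ as $\vartheta$, we have proved (i), and $m\lesssim|\La|$.

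\subsection*{Reduction to an ordinary differential system for $n\ge4$}
We construct a $C^1$ function $\tilde\La$, with positive entries, such that
\begin{equation}\label{sys}
\tilde\La=\La+o(|\tilde\La|),\qquad m\lesssim|\tilde\La|,\qquad\frac d{dt}h_j(\tilde\La_j)=-c_n(\GG\tilde\La)_j+o(|\tilde\La|).
\end{equation}
By \eqref{L1} and \eqref{all}, $\dot m\le-\frac{\lambda_1}2m+C|\La|$. Differentiating $m/g$, we see that
\begin{equation}\label{slow}
\text{if }g>0,\quad\dot g=o(g)\quad\text{and}\quad|\La|\le Cg+o(m),\quad\text{then }m\lesssim g .
\end{equation}

Let $n=4,5$. Write the error in \eqref{FJ} as $\epsilon_j(t)(|\La|+J)$, with $\epsilon_j$ continuous and tending to $0$. Put $\tilde F_j=F_j+\int_t^\infty\epsilon_jJ$. By \eqref{Fm}, \eqref{Fh} and \eqref{all},
$$\tilde F_j\gtrsim m,\qquad\tilde F_j=h_j(\La_j)+O(m),\qquad\frac d{dt}\tilde F_j=-c_n(\GG\La)_j+o(|\La|).$$
Define $\tilde\La_j$ by $h_j(\tilde\La_j)=\tilde F_j$. Since $h_j'(s)\to\infty$ as $s\to0$, we have $\tilde\La=\La+o(m)$. The sum $\Sigma=\sum_j\tilde F_j$ satisfies $|\dot\Sigma|\lesssim|\La|=o(\Sigma)$. Moreover $|\tilde\La|\asymp g$, where $g=\Sigma/|\log\Sigma|$ for $n=4$ and $g=\Sigma^3$ for $n=5$. So \eqref{slow} gives $m\lesssim|\tilde\La|$, and \eqref{sys} follows.

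Let $n\ge6$. Write the error in \eqref{FJ} as $\epsilon_j(t)(|\La|-F_jJ)$, and define $\tilde\La_j$ by
$$h_j(\tilde\La_j)=F_j\exp\Big(-\int_t^\infty\epsilon_jJ\Big)=h_j(\La_j)+O(m\omega_j).$$
Then $\frac d{dt}h_j(\tilde\La_j)=-c_n(\GG\La)_j+o(|\La|)$. For $n\ge7$ it is immediate that $\tilde\La_j/\La_j\to1$.

For $n=6$ the same conclusion requires $m\omega_j\to0$. Multiply the identity of Lemma \ref{proj} by $\La_j$ and sum. Since $\|\La_j\zeta_j\|_2\lesssim\mu_j$, we get $|\mu|^4\lesssim|\mu|D+D^2$. Hence $|\mu|^3\lesssim D$ and $\EE\lesssim D^{4/3}$, which gives $\EE\lesssim t^{-2}$. By \eqref{speed} and \eqref{length}, $|\mu|\lesssim\EE^{1/4}$, so $|\La|\lesssim1/t$. Then $m\lesssim1/t$ by \eqref{slow}, and $\omega_j\lesssim1+\int^t|\La|\lesssim\log t$, as required.

For all $n\ge6$ we now have the first and third parts of \eqref{sys}. They give $|\frac d{dt}\tilde\La|=o(|\tilde\La|)$, and \eqref{slow} with $g=|\tilde\La|$ gives the second.

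\subsection*{Solving the system}
For $n=4$ let $X=\theta$. For $n\ge5$ let $X$ minimize, as in \cite{CDM}, the function
$$\frac{\nu c_n}2X\cdot\GG X-\frac{c_*}{2-\nu}\sum_jX_j^{2-\nu}\qquad\text{on }[0,\infty)^k .$$
Since $0<\nu<2$, a minimizer exists. Its entries are positive, since increasing a zero entry lowers the value. Thus $\nu c_n(\GG X)_j=c_*X_j^{1-\nu}$. In both cases $X$ and $\GG X$ have positive entries.

Let $M_+=\max_j\tilde\La_j/X_j$ and $M_-=\min_j\tilde\La_j/X_j$. These functions are locally Lipschitz. If the maximum is attained at $i$ and the minimum at $j$, the signs of the entries of $\GG$ give
$$(\GG\tilde\La)_i\ge M_+(\GG X)_i,\qquad(\GG\tilde\La)_j\le M_-(\GG X)_j-c(M_+-M_-).$$
We insert these bounds in \eqref{sys}, using $o(|\tilde\La|)=o(M_-)+o(M_+-M_-)$.

For $n\ge5$ we obtain, almost everywhere,
$$\frac d{dt}M_+^{-\nu}\ge1+o(1),\qquad\frac d{dt}M_-^{-\nu}\le1+o(1).$$
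Since $M_-\le M_+$, both are $t^{-1/\nu}(1+o(1))$. This is (iii), with $\beta_j=X_j^{2/(n-2)}$.

For $n=4$ we have $c_4=8\sqrt2\,\pi^2$, and we obtain
$$\frac d{dt}(\log M_+)^2\ge\sqrt2\rho+o(1),\qquad\frac d{dt}(\log M_-)^2\le\sqrt2\rho+o(1)-c\Big(\frac{M_+}{M_-}-1\Big).$$
Hence $(\log M_\pm)^2=\sqrt2\rho\,t\,(1+o(1))$. The same inequalities then give
$$\frac d{dt}\log\frac{M_+}{M_-}\le t^{-1/2}\Big(o(1)-c\log\frac{M_+}{M_-}\Big),$$
so $M_+/M_-\to1$. This proves (ii). \qed

\section{Linear theory}\label{s:linear}

It remains to prove Proposition \ref{lin}.

\subsection*{Proof of part (a)}
On $L^r(\Omega)\times\R^{k(n+1)}$ the problem is a compact perturbation of the identity, so it suffices to prove the estimate. By the Hardy--Littlewood--Sobolev inequality, $(-\Delta)^{-1}$ maps $L^{\hat r}$ to $L^r$. Also $\|A\psi\|_{\hat r}\le\|A\|_{n/2}\|\psi\|_r$. If the estimate fails, there is therefore a sequence of solutions with $\delta\to0$ and
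$$\|\psi\|_r+\sum\mu_j^{n/\hat r}|c_{jl}|=1,\qquad\|g\|_{\hat r}+\sum\mu_j^{n/r}|\tau_{jl}|\to0 .$$
Changing $g$ by $o(1)$, we may replace $A$ by $\sum_jpU_j^{p-1}$.

Fix $j$. The functions $\psi_j(y)=\mu_j^{n/r}\psi(\xi_j+\mu_jy)$ are bounded in $L^r$ and in $W^{2,\hat r}_{loc}$. Along a subsequence they converge in $L^{\hat r}_{loc}$ to some $\Psi\in L^r(\R^n)$, and $\mu_j^{n/\hat r}c_{jl}\to\bar c_l$. The limit satisfies
$$L\Psi=-\sum_l\bar c_lW_l,\qquad\int\Psi W_l=0 .$$
Test the equation with $Z_i\chi(\cdot/R)$, where $\chi$ is a cut-off equal to $1$ near the origin. The function $L(Z_i\chi(\cdot/R))$ is $O(R^{-n})$ and is supported where $|y|\lesssim R$. Its integral against $\Psi$ is $O(R^{-n/r})$, so $\bar c_i=0$. Thus $L\Psi=0$, and $\Psi$ is bounded by interior estimates. It is a combination of the $Z_l$, and the conditions $\int\Psi W_l=0$ force $\Psi=0$.

Local convergence, together with H\"older's inequality on $\{|y|>R\}$, now gives
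$$\|U_j^{p-1}\psi\|_{\hat r}=\|U^{p-1}\psi_j\|_{L^{\hat r}}\to0 .$$
The equation then gives $\|\psi\|_r\to0$, contrary to the normalization. \qed

\subsection*{Proof of part (b)}
Let $\Psi\in\dot H^1(\R^n)$ satisfy $\int\Psi Y=0$. This means that $\Psi$ is $Q$-orthogonal to $\eta$. Since $Q(\eta)<0$ and $Q$ has index one, $Q(\Psi)\ge0$, with equality only if $\Psi$ lies in the kernel of $Q$. If in addition $\int\Psi W_l=0$ for all $l$, then $Q(\Psi)>0$ unless $\Psi=0$.

Suppose (b) fails. Then there is a sequence with $\delta\to0$, $\|\psi\|=1$ and $\limsup Q_V(\psi)\le0$, along which all $\La_j\langle\psi,Y\rangle_j$ and $\La_j\langle\psi,W_l\rangle_j$ tend to zero. Let $\Psi_j$ be weak limits in $\dot H^1(\R^n)$ of $\La_j\psi(\xi_j+\mu_j\cdot)$. They satisfy the orthogonality conditions above, and
$$\sum_j\int|\nabla\Psi_j|^2\le1\le\lim\int pV^{p-1}\psi^2=\sum_j\int pU^{p-1}\Psi_j^2 .$$
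So the $\Psi_j$ do not all vanish, while $\sum_jQ(\Psi_j)\le0$. This is a contradiction. \qed

\end{document}
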